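# The inviscid limit of three-dimensional MHD with no-slip insulating walls: Hartmann layers and anomalous dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the vanishing viscosity and resistivity limit for three-dimensional incompressible MHD in a channel with no-slip insulating walls crossed by the magnetic field. The solutions converge uniformly to an ideal flow plus a Hartmann layer of amplitude O(1). The ideal flow obeys a nonlocal friction law that depends on the magnetic Prandtl number, and the dissipation converges to an explicit wall integral. For smooth compatible data of any size this holds on a short time interval. It continues to hold as long as the ideal flow is smooth and its layers are spectrally stable. We prove that layers with small slip are stable, that layers with large slip can be unstable, and that a growing mode destroys every polynomial stability bound.

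## 1. Introduction

### The problem

Let $\Omega=\mathbb T^2\times(0,1)$, with coordinates $(x,y)$, boundary $\Gamma$ and inward normal $n$. Write $a=(a_\tau,a_3)$ and $a_n=a\cdot n$. For pairs of vector fields $V=(U,B)$ and $W=(w,b)$ set
$$\mathsf JW=(b,w),\qquad \mathsf DW=(\mu w,\mu^{-1}b),\qquad Q(V,W)=U\cdot\nabla W-B\cdot\nabla \mathsf JW .$$
The MHD equations with viscosity $\varepsilon\mu$ and resistivity $\varepsilon/\mu$ are
$$\partial_tV+Q(V,V)+(\nabla p,0)=\varepsilon\mathsf D\Delta V+(f,0),\qquad \operatorname{div}U=\operatorname{div}B=0. \tag{1.1}$$
The magnetic Prandtl number $\mu^2>0$ is arbitrary and fixed, and $f$ is smooth.

Let $\bar B$ be a constant applied field and $\bar V=(0,\bar B)$. The walls are insulating: $B-\bar B$ extends continuously to a decaying potential field outside $\Omega$. With $|D|=(-\Delta_x)^{1/2}$, $\mathcal R=\nabla_x|D|^{-1}$ and $\mathcal Mb=b_\tau-\mathcal Rb_n$, the boundary conditions are
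$$U=0,\qquad \mathcal M(B-\bar B)=0\quad\text{on }\Gamma. \tag{1.2}$$
The natural spaces for $V-\bar V$ are
$$\mathcal H=\Big\{W\in L^2:\ \operatorname{div}w=\operatorname{div}b=0,\ w_n|_\Gamma=0,\ \int b_3=0\Big\},$$
$$\mathcal V=\{W\in\mathcal H\cap H^1:\ w=0,\ \mathcal Mb=0\text{ on }\Gamma\}.$$
With $\|\cdot\|$ the $L^2(\Omega)$ norm, the energy (including the exterior field) and the dissipation are
$$\mathcal E(W)=\tfrac12\|W\|^2+\tfrac12\big\||D|^{-1/2}b_n\big\|_{L^2(\Gamma)}^2,\qquad \mathcal D(W)=\mu\|\nabla w\|^2+\mu^{-1}\|\operatorname{curl}b\|^2 .$$

### Previous results

For the Navier–Stokes equations with no-slip walls, the inviscid limit for general smooth data is open. A central question in MHD is whether a magnetic field makes this limit provable.

- Cui, Li and Xie [3,4] proved the limit for two-dimensional compressible MHD with a transverse field. They take either zero resistivity, or small data and a Neumann condition on the tangential field. In those settings no O(1) layer forms.
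- Liu, Xie and Yang [11] justified the Prandtl expansion in two dimensions, for a nondegenerate tangential field and a perfectly conducting wall. Wang and Xin [17] treated the special data $U=\pm B$ with Prandtl number tending to 1.
- Recent three-dimensional results [10,14] are conditional criteria of Kato type.
- With insulating walls, a transverse field creates the O(1) layer of Hartmann [9]. The resulting wall law is classical at the formal level; see Stewartson [16] and Gérard-Varet and Prestipino [7].
- Stability theorems for such layers are due to Desjardins, Dormy and Grenier [5] and, for large amplitude, Rousset [15]. They concern a rapidly rotating regime in which the induced field disappears in the limit, so the limit is not ideal MHD.
- The theory of noncharacteristic layers [8,13], when applied to these physical systems, requires flow through the wall.

To our knowledge, the limit from (1.1)–(1.2) to ideal MHD has not been justified for general multidimensional flows, even for small layers. Nor has the limit problem been shown to be well posed.

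### Results

The **limit problem** is (1.1) with $\varepsilon=0$ and
$$U_n=0,\qquad \mathcal M(B-\bar B)=\mu s\,U_\tau\quad\text{on }\Gamma,\qquad s=\operatorname{sgn}B_n . \tag{1.3}$$
We consider smooth solutions $V^0=(U^0,B^0)$ with values in $\bar V+\mathcal H$ and with $h:=B^0_n|_\Gamma$ nowhere zero. No condition is imposed on the field in the interior.

At a wall point $(t,x)$ the Hartmann layer is
$$L(t,x,Y)=-(U^0,\mu sU^0)|_\Gamma\;e^{-|h|Y}.$$
Let $L^\varepsilon$ be the sum of the layers of the two walls, with $Y$ equal to the distance to the wall divided by $\varepsilon$.

For fixed $(t,x)$, the **profile** $V^0|_\Gamma+L(Y)$ is a steady solution of (1.1) in $\{Y>0\}$ with $\varepsilon=1$ and $f=0$. A **mode** is a nonzero solution $e^{\lambda t+i\xi\cdot x}W(Y)$ of the equations linearized at the profile, with
$$\xi\in\mathbb R^2\setminus0,\qquad W\in H^2(0,\infty),\qquad w(0)=0,\qquad b_\tau(0)=i\xi|\xi|^{-1}b_3(0).$$
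The profile is **stable** if it has no mode with $\operatorname{Re}\lambda\ge0$.

Given smooth $V_0\in\bar V+\mathcal H$, eliminate the pressure from (1.1) with the Leray projector $\mathbb P$. This determines a formal Taylor series for $V-\bar V$ at $t=0$, whose coefficients are polynomials in $\varepsilon$.

- The data $(V_0,f)$ are **ideally compatible** if, for $\varepsilon=0$, all coefficients satisfy $\mathcal Mb=\mu sw_\tau$ on $\Gamma$.
- They are **compatible** if, for every $\varepsilon$, all coefficients lie in $\mathcal V$.

These conditions are necessary for the respective solutions to be smooth up to $t=0$. The second is the stronger one and is a real restriction. It holds for every flow started from rest, $V_0=\bar V$, by a force that is flat (vanishes to infinite order) at $t=0$.

**Theorem 1 (the limit problem).** For ideally compatible data with $B_0\cdot n\ne0$ on $\Gamma$, the limit problem has a unique smooth solution on some interval $[0,T]$. It satisfies
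$$\frac d{dt}\mathcal E(V^0-\bar V)+\mu\int_\Gamma|h||U^0|^2=\int_\Omega f\cdot U^0. \tag{1.4}$$

For each $J$, Section 4 constructs an approximate solution $V^a=V^0+L^\varepsilon+O(\varepsilon)$ with residual $O(\varepsilon^J)$.

**Theorem 2 (the inviscid limit).** Let $V^0$ be a smooth solution of the limit problem on any interval $[0,T]$, with $h\neq0$ and all profiles stable. Let $J\ge3$. There are $c,C>0$ with the following property for small $\varepsilon$. If $V^\varepsilon(0)\in\bar V+\mathcal V\cap H^2$ and
$$\delta:=\sum_{k\le2}\varepsilon^k\|V^\varepsilon(0)-V^a(0)\|_{H^k}\le c\,\varepsilon^{3/2},$$
then (1.1)–(1.2) has a unique strong solution on $[0,T]$, and
$$\sup_{[0,T]}\big(\|V^\varepsilon-V^a\|+\varepsilon^{3/2}\|V^\varepsilon-V^a\|_{L^\infty}\big)\le C(\delta+\varepsilon^J). \tag{1.5}$$
Moreover, uniformly for $t\le T$,
$$\|V^\varepsilon-V^0\|\le C\sqrt\varepsilon,\qquad \|V^\varepsilon-V^0-L^\varepsilon\|_{L^\infty}\le C(\varepsilon+\varepsilon^{-3/2}\delta), \tag{1.6}$$
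$$\varepsilon\int_0^t\mathcal D(V^\varepsilon)=\mu\int_0^t\!\!\int_\Gamma|h||U^0|^2+O(\varepsilon). \tag{1.7}$$

Let $\mathcal U^\varepsilon(t,t_0)$ be the propagator on $\mathcal H$ of (1.1)–(1.2) linearized at $V^a$. Under the hypotheses of Theorem 2 it is bounded uniformly in $\varepsilon$ (Proposition 8).

**Theorem 3 (the stability hypothesis).** There are $\delta_0,A_0>0$, depending only on $\mu$, such that the following hold.

(a) A profile with $|U^0|\le\delta_0|h|$ is stable, whatever the tangential field.

(b) A profile with $|U^0|\ge A_0|h|$ whose tangential field vanishes at $Y=0$ has a mode with $\operatorname{Re}\lambda>0$.

(c) If some profile of $V^0$ has a mode with $\operatorname{Re}\lambda>0$, then for every $K$ and all small $\varepsilon$,
$$\sup_{0\le t_0\le t\le T}\|\mathcal U^\varepsilon(t,t_0)\|\ge\varepsilon^{-K}.$$

**Corollary 4 (no smallness or spectral assumption).** Let $(V_0,f)$ be compatible and independent of $\varepsilon$, with $B_0\cdot n\neq0$ on $\Gamma$. There is $T>0$ such that, for small $\varepsilon$, the solution with $V^\varepsilon(0)=V_0$ exists on $[0,T]$ and satisfies (1.6)–(1.7) with $\delta=0$.

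Suppose in addition that $V_0=\bar V$ and $f=\alpha(t)f_0(x,y)$, where $\alpha$ is flat at $0$ and positive for $t>0$, and $\int f_{0,\tau}(x,0)\,dx\ne0$. Then
$$\lim_{\varepsilon\to0}\varepsilon\int_0^t\mathcal D(V^\varepsilon)>0\qquad\text{for every }t\in(0,T],$$
and different values of $\mu$ give different limits $V^0$.

We do not treat compressible fluids or neutral modes, and Theorem 3(c) is a linear statement.

### Method

The perturbation $b_n$ does not vanish on an insulating wall, and it multiplies a shear of size $1/\varepsilon$. The usual Hardy inequality argument therefore fails, even for small layers. Two observations replace it.

1. At long wavelengths, $b_n$ only changes the thickness of the layer. Subtracting this change completes a square in the energy identity.
2. The Alfvén wave travelling toward the wall controls the trace of $b_n$.

Wavelengths of order $\varepsilon$ are handled by spectral stability and frozen coefficients, in the spirit of [13,15].

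## 2. Preliminaries

Let $d$ be the distance to $\Gamma$. A reflection exchanges the two walls, so we do local computations at $y=0$.

If $V$ and $W$ are divergence free, the magnetic component of $Q(V,W)+Q(W,V)$ is
$$-\operatorname{curl}(w\times B+U\times b). \tag{2.1}$$
Call a source $F=(F^u,F^b)$ *admissible* if $\operatorname{div}F^b=0$ and $\int F^b_3=0$. Thus $Q(V,W)+Q(W,V)$ is admissible.

For divergence-free $b$ we have $\|b_n\|_{H^{-1/2}(\Gamma)}\lesssim\|b\|$. Hence $\mathcal E(W)\simeq\|W\|^2$ on $\mathcal H$.

For $\beta$ of mean zero and a horizontal field $a(x)$,
$$\Big|\int_{\mathbb T^2}\beta\,a\cdot\mathcal R\beta\Big|\lesssim\|\nabla a\|_\infty\|\beta\|_{H^{-1/2}}^2 . \tag{2.2}$$
This is Rellich's identity: take $\phi=e^{y|D|}|D|^{-1}\beta$ and integrate the divergence of $(a\cdot\nabla\phi)\nabla\phi-\frac12|\nabla\phi|^2a$ over $y<0$.

Below, $P$ is either the identity or the projection onto horizontal frequencies $|k|\le k_0$.

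**Lemma 5.** Let $V$ be smooth and divergence free, with $U_n=0$ on $\Gamma$. Let $W=PW$ be smooth with values in $\mathcal H$, and let $\partial_tW+PQ(V,W)+(\nabla p,0)=F$. Then
$$\frac d{dt}\mathcal E(W)+\int_\Gamma B_n\,w_\tau\cdot\mathcal Mb\le C\big(\|\nabla V\|_\infty\|W\|^2+\|F\|\|W\|\big).$$

*Proof.* Put $\phi=|D|^{-1}b_n$. Multiplication by $W$ gives
$$\frac d{dt}\tfrac12\|W\|^2=\int F\cdot W-\int_\Gamma B_nw_\tau\cdot(\mathcal Mb+\nabla_x\phi).$$
The field $g=\partial_tb-P\operatorname{curl}(w\times B+U\times b)$ is divergence free. By (2.1), $\|g\|\lesssim\|F\|+\|\nabla V\|_\infty\|W\|$. Its normal trace is $\partial_tb_n+P\operatorname{div}_x(B_nw_\tau+b_nU_\tau)$. Hence
$$\frac d{dt}\tfrac12\big\||D|^{-1/2}b_n\big\|^2_{L^2(\Gamma)}=\int_\Gamma\big(g_n\phi+B_nw_\tau\cdot\nabla_x\phi+b_nU_\tau\cdot\mathcal Rb_n\big).$$
Add the two identities and use (2.2). ∎

Let $\mathcal AW=-(\mu\mathbb P\Delta w,\mu^{-1}\Delta b)$, with domain $\mathcal V\cap H^2$. It is positive and self-adjoint for the inner product of $2\mathcal E$, its form is $\mathcal D$, and $\|W\|_{H^2}\lesssim\|\mathcal AW\|$.

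For $w$ this is the theory of the Stokes operator. For $b$, the form is found by integration by parts. To solve $-\Delta b=g$, first find $b_3$ with $\partial_nb_n=|D|b_n$, and then $b_\tau$ with boundary value $\mathcal Rb_n$. Then $\operatorname{div}b$ is harmonic and vanishes on $\Gamma$, so it is zero.

Extending $b$ by its exterior potential field shows that $\mathcal D(W)\ge\|\mathsf D^{1/2}\nabla W\|^2$ on $\mathcal V$.

Write $\|\cdot\|_I$ for the $L^2(I\times\Omega)$ norm, where $I=[t_0,t_1]$. If $\partial_tW+(\nabla p,0)=\varepsilon\mathsf D\Delta W+G$ with $W(t)\in\mathcal V$, then testing with $\mathcal AW$ gives
$$\sqrt\varepsilon\,\|(\partial_tW,\nabla p)\|_I+\varepsilon^{3/2}\|\nabla^2W\|_I+\varepsilon\sup_I\|\nabla W\|\lesssim\sqrt\varepsilon\,\|G\|_I+\varepsilon\|\nabla W(t_0)\|. \tag{2.3}$$

## 3. The limit problem

**Proposition 6.** Let $V$ be smooth and divergence free on $[0,T]\times\bar\Omega$, with $U_n=0$ and $B_n\ne0$ on $\Gamma$. Let $F$ be smooth, admissible and flat at $t=0$. For $\sigma\in\{0,1\}$, the problem
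$$\partial_tW+Q(V+\sigma W,W)+Q(W,V)+(\nabla p,0)=F,\qquad \mathcal Mb=\mu sw_\tau\text{ on }\Gamma \tag{3.1}$$
has a smooth solution with values in $\mathcal H$ that is flat at $t=0$. It exists on $[0,T]$ if $\sigma=0$, and for a short time if $\sigma=1$.

*Proof.* Put $\hat V=V+\sigma W$. While $\sigma\|W\|_\infty$ is small, there are fixed $c,d_0>0$ such that, near each wall,
$$s\hat B_n-|\hat U_n|\ge c\qquad\text{for }d\le d_0. \tag{3.2}$$

*Step 1: a truncated problem.* Apply $P$ to (3.1) and seek $W=PW$. Take $W_\tau$ and $\beta=b_3|_{y=0}$ as unknowns, and set $W_3=(0,\beta)-\int_0^y\operatorname{div}_xW_\tau$. Eliminate $p$ with $\mathbb P$. The horizontal equations, and the normal induction equation at $y=0$, form a finite system in the single space variable $y$:
$$\partial_tW_\tau+P(\hat U_3-\hat B_3\mathsf J)\partial_yW_\tau=\mathbf f,\qquad\partial_t\beta=\mathbf g,\qquad b_\tau-\mu sw_\tau=\mathcal Rb_n\text{ on }\Gamma .$$
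The remaining equations and $w_3|_{y=1}=0$ follow from this system by integration in $y$. Indeed, the projected expression for $\partial_tW$ is divergence free and its velocity part is tangent to $\Gamma$.

The principal matrix is symmetric. By (3.2) it is invertible at the walls, and the condition $b_\tau=\mu sw_\tau$ is maximal and strictly dissipative. The classical linear theory [1, Ch. 9] therefore applies to given flat right-hand sides on $[0,t_*]$. In space-time Sobolev norms it gives a solution with
$$t_*^{-1/2}\|(W_\tau,\beta)\|_{H^m}+\|W_\tau|_\Gamma\|_{H^m}\lesssim t_*^{1/2}\|(\mathbf f,\mathbf g)\|_{H^m}+\|\mathcal Rb_n\|_{H^m}.$$

The terms $\mathbf f,\mathbf g$ contain no $t$- or $y$-derivatives of the unknowns. For the pressure, write each Fourier mode with the Neumann Green function and integrate by parts once. This leaves only integrals and wall values of undifferentiated terms. Also $\|\mathcal Rb_n\|_{H^m}\le C_{k_0}\|(W_\tau,\beta)\|_{H^m}$.

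Hence the Picard iteration gains a factor $t_*^{1/2}$ in the norm on the left. It is bounded for large $m$ and contracts for $m=0$. As in [1, Ch. 11], we obtain a smooth solution, which continues while its derivatives stay bounded and (3.2) holds.

*Step 2: bounds independent of $k_0$.* Let $m\ge6$ and $\|W\|_m^2=\sum_{|\alpha|\le m}\|\partial^\alpha_{t,x,y}W(t)\|^2$. Let $\Phi$ denote increasing functions of $\|W\|_{m-1}$, which are constants if $\sigma=0$. In a product of two derivatives of total order at most $m+1$, the lower one is bounded in $L^\infty$ by the $(m-1)$-norm.

Choose $\chi\in C_c^\infty(0,1)$ equal to 1 for $d\ge d_0$, and set
$$\mathcal G_m=1+\|W\|_{m-1}^2+\sum_{|\alpha|\le m}\mathcal E(\partial_{t,x}^\alpha W)+\sum_{|\alpha|\le m-1}\|\chi\,\partial^\alpha_{t,x,y}\operatorname{curl}W\|^2 .$$
Apply Lemma 5 to $\partial_{t,x}^\alpha W$. Its boundary term is nonnegative by (3.2). The curl of the equation is a symmetric system without pressure, so the last sum obeys an ordinary energy estimate. Thus
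$$\mathcal G_m'\le\Phi\,(1+\|W\|_m^2).$$

We claim that $\|W\|_m^2\le\Phi\,\mathcal G_m$. Let $T_j$ be the part of $\|W\|_m$ with at most $j$ derivatives in $y$. Call a term *controlled* if its norm is at most $\Phi\,(T_j+\mathcal G_m^{1/2})$. By induction on $j$, it suffices to control $\partial_y\partial^\alpha W$ when $|\alpha|\le m-1$ and $\alpha$ has at most $j$ derivatives in $y$.

The divergence condition controls $\partial_y\partial^\alpha W_3$. The third momentum equation then controls $\partial_y\partial^\alpha p$.

Apart from the source, $\Delta p$ is a sum of terms $P(\partial_ia_l\,\partial_lc_i)$ with $a,c$ divergence free. After differentiation, such a product can be written as $\partial_i(a_l\partial_lc_i)$ or as $\partial_l(c_i\partial_ia_l)$. This removes one derivative from the more differentiated factor, so $\Delta\partial^\alpha p$ is controlled in $H^{-1}$. Now
$$\|\nabla q\|\lesssim\|\partial_yq\|+\|\Delta q\|_{H^{-1}}.$$
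To see this, subtract the solution of the Dirichlet problem and check the harmonic modes $\cosh|k|(y-\frac12)$ and $\sinh|k|(y-\frac12)$. Hence $\nabla\partial^\alpha p$ is controlled.

For the Elsässer variables $z^\pm=w\pm b$, the equations now control $P\big((\hat U_3\mp\hat B_3)\partial_y\partial^\alpha z_\tau^\pm\big)$. Where $d\le d_0$, the coefficient has a fixed sign by (3.2), so $\partial_y\partial^\alpha z^\pm_\tau$ is controlled there. Elsewhere it is controlled by $\chi\partial^\alpha\operatorname{curl}W$ and $\nabla_x\partial^\alpha W_3$. This proves the claim.

Thus $\mathcal G_m'\le\Phi\,\mathcal G_m$ and $\mathcal G_m(0)=1$. The case $m=6$ gives a time interval independent of $k_0$ on which (3.2) persists. It is all of $[0,T]$ if $\sigma=0$. Induction on $m$ bounds all derivatives on that interval. Let $k_0\to\infty$ and use compactness. ∎

*Proof of Theorem 1.* Borel's construction gives a smooth $V$ with the prescribed Taylor series. It preserves linear constraints, so $V\in\bar V+\mathcal H$ and $V$ satisfies (1.3). Its residual is flat and admissible, and Proposition 6 with $\sigma=1$ corrects it to a solution.

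Uniqueness follows from Lemma 5. The computation in that lemma, with
$$\partial_tB^0_n+\operatorname{div}_x(B^0_nU^0_\tau)=0\quad\text{on }\Gamma, \tag{3.3}$$
gives (1.4). ∎

For $\sigma=0$ we can also find a smooth solution with any smooth admissible source and any smooth boundary values of $w_n$ and $\mathcal Mb-\mu sw_\tau$, provided $w_n$ has mean zero on each wall. Lift the boundary values by divergence-free fields, extend everything slightly to negative times, and cut the source off there.

## 4. Approximate solutions

Set $\theta=-sYL$. This is the derivative of the layer with respect to $h$. Since $\mathsf DL=s\mathsf JL$,
$$(\mathsf D\partial_Y+h\mathsf J)L=0,\qquad(\mathsf D\partial_Y+h\mathsf J)\theta=-\mathsf JL,\qquad\theta|_{Y=0}=0 . \tag{4.1}$$

**Proposition 7.** Let $V^0$ be a smooth solution of the limit problem on $[0,T]$ with $h\ne0$. For each $J\geq 1$ there is a smooth $V^a\in\bar V+\mathcal V$ that solves (1.1) up to an admissible residual $R=O(\varepsilon^J)$ in $L^\infty$, with
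$$V^a=V^0+L^\varepsilon+\varepsilon V^r,\qquad|\partial_{t,x}^\alpha(\varepsilon\partial_y)^kV^r|\le C_{\alpha,k}. \tag{4.2}$$
If the data of $V^0$ are compatible, one can arrange $V^a(0)=V_0$.

*Proof.* Seek $\sum\varepsilon^j(V^j+L^j(t,x,y/\varepsilon))$ with $L^0=L$, and a pressure of the same form. The layer terms are to decay exponentially in $Y$, with all derivatives. For $j\ge1$ the interior equations are
$$\partial_tV^j+Q(V^0,V^j)+Q(V^j,V^0)+(\nabla p^j,0)=\mathsf D\Delta V^{j-1}-\sum_{0<i<j}Q(V^i,V^{j-i}). \tag{4.3}$$

Suppose the terms of index less than $j$ are known. The divergence condition gives $L^j_3=\int_Y^\infty\operatorname{div}_xL_\tau^{j-1}$. The condition $U_n=0$ then fixes $U^j_n|_\Gamma$, which has mean zero.

Expand the interior terms in Taylor series at the wall. At order $\varepsilon^{j-1}$, the normal momentum equation determines the $j$-th layer pressure by integration from $Y=\infty$. The horizontal equations read
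$$\partial_Y(\mathsf D\partial_Y+h\mathsf J)L^j_\tau=-B^j_n|_\Gamma\,\mathsf J\partial_YL+S^j,$$
where $S^j$ is known and decays exponentially. The matrix $h\mathsf D^{-1}\mathsf J$ has eigenvalues $\pm|h|$ and constant eigenvectors. By (4.1), the decaying solutions are
$$L^j_\tau=(a^j,\mu sa^j)e^{-|h|Y}+B^j_n|_\Gamma\,\theta+\Sigma^j,$$
with $\Sigma^j$ known and $a^j(t,x)$ free.

Since $\theta(0)=0$, the tangential conditions in (1.2) prescribe $U_\tau^j+a^j$ and $\mathcal MB^j+\mu sa^j$. Eliminating $a^j$ prescribes $\mathcal MB^j-\mu sU^j_\tau$. Section 3 now gives $V^j$, and hence $a^j$ and $L^j$. The normal induction equation in the layer holds automatically, because its formal residual is divergence free and decays in $Y$.

Truncate at order $J$. Realize the layer as $(\partial_y\Psi,-\operatorname{div}_x\Psi)$, where
$$\Psi=-\chi(y)\sum_{j\le J}\varepsilon^{j+1}\int_{y/\varepsilon}^\infty L^j_\tau\,dY$$
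and $\chi$ is a cutoff equal to 1 near the wall. The boundary conditions then hold up to $\varepsilon^{J+1}$ times smooth functions, whose normal parts have mean zero. A divergence-free lift removes these. This gives (4.2) and the bound on $R$, which is admissible by (2.1).

For compatible data, the coefficient of $\varepsilon^j$ in the formal Taylor series, $j\geq1$, is a formal solution of (4.3). It has values in $\mathcal V$ and vanishes at $t=0$. The layer $L^0$ is flat at $t=0$. If the layers of index less than $j$ are flat, then so are the boundary data for $V^j$. Borel's lemma and Proposition 6 let us choose $V^j$ with this Taylor series. Then $a^j$ and $L^j$ are flat as well. By induction, $V^a(0)=V_0$. ∎

## 5. The uniform linear estimate

Let $\mathcal LW=Q(V^a,W)+Q(W,V^a)$. On $I=[t_0,t_1]\subset[0,T]$ consider
$$\partial_tW+\mathcal LW+(\nabla p,0)=\varepsilon\mathsf D\Delta W+F,\qquad W(t)\in\mathcal V, \tag{5.1}$$
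with $F$ admissible. For fixed $\varepsilon$ this is a lower-order perturbation of $\partial_t+\varepsilon\mathcal A$, so it is well posed. Write $\|\cdot\|_{I,\Gamma}$ and $\|\cdot\|_{I,y}$ for the $L^2$ norms in $(t,x)$ on the walls and at height $y$.

**Proposition 8.** If all profiles are stable, then for small $\varepsilon$
$$\sup_I\|W\|+\sqrt\varepsilon\,\|\nabla W\|_I+\|b\|_{I,\Gamma}\le C\big(\|W(t_0)\|+\|F\|_{L^1(I;L^2)}\big),$$
with $C$ independent of $\varepsilon$ and $I$.

### 5.1 Basic bounds

Put $c_0=\frac14\min|h|$. Then $L$, $\theta$ and their derivatives are $O(e^{-3c_0Y})$. Define the layer norm
$$[g]=\varepsilon^{-1/2}\|e^{-c_0d/\varepsilon}g\|_I .$$
Integration from the wall gives
$$[g]\lesssim\sup_y\|g\|_{I,y},\qquad[g]\lesssim\|g\|_{I,\Gamma}+[\varepsilon\partial_yg]\le\|g\|_{I,\Gamma}+\sqrt\varepsilon\,\|\partial_yg\|_I . \tag{5.2}$$
For a strong solution set
$$\Lambda^2=\|W(t_0)\|^2+\varepsilon^2\|\nabla W(t_0)\|^2+\|W\|_I^2+\|F\|_I^2,$$
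$$N^2=\varepsilon\|\nabla W\|_I^2+\|b\|_{I,\Gamma}^2+\Lambda^2 .$$
Then $[W]\lesssim N$. By (4.2), $\sqrt\varepsilon\,\|\mathcal LW\|_I\lesssim N$. So (2.3) gives
$$\sqrt\varepsilon\,\|(\partial_tW,\nabla p)\|_I+\varepsilon^{3/2}\|\nabla^2W\|_I\lesssim N. \tag{5.3}$$

Since $U^a=w=0$ on $\Gamma$, we have $\int Q(V^a,W)\cdot W=0$, and the magnetic part of $\mathcal LW$ has zero normal trace. Hence
$$\frac d{dt}\mathcal E(W)+\varepsilon\mathcal D(W)=\int(b_3\mathsf J-w_3)\partial_yL^\varepsilon\cdot W+O(\|W\|^2+\|F\|\|W\|). \tag{5.4}$$

We prove $N\lesssim\Lambda$ separately for low, middle and high horizontal frequencies.

### 5.2 Low frequencies

This is the main step. It needs neither stability nor smallness of the layer.

**Lemma 9.** There is $\eta>0$ such that, for small $\varepsilon$, $N\lesssim\Lambda$ whenever $W$ and $p$ have frequencies in $\varepsilon|k|\le\eta$.

*Proof.* Implicit constants are independent of $\eta$ and of a large parameter $M$ introduced below. We take $\varepsilon\le\eta$ small depending on both.

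*Step 1: small terms.* In each half of the channel, let $\beta$ be the value of $b_3$ on the adjacent wall. Since $\partial_yW_3=-\operatorname{div}_xW_\tau$, (5.2) gives
$$[\varepsilon\nabla_xW]+[w_3]+[b_3-\beta]\lesssim\eta N. \tag{5.5}$$
For any $q$ with these frequencies, the trace inequality in $y$ gives
$$\sup_y\|\nabla_xq\|_{I,y}\lesssim(\eta/\varepsilon)^{1/2}\|\nabla q\|_I. \tag{5.6}$$
The $H^{-1/2}$ bound for normal traces, applied to $b$ and $\partial_tb$, together with (5.3) and (5.6), gives
$$\sqrt\varepsilon\,\|\beta(t)\|_{L^2}\lesssim\sqrt\eta\,\|W(t)\|,\qquad\varepsilon\|\partial_t\beta\|_{I,\Gamma}+[\varepsilon\nabla_xp]\lesssim\sqrt\eta\,N. \tag{5.7}$$

*Step 2: modulating the thickness.* Work in $y<\frac12$, and evaluate $L,\theta$ at $Y=y/\varepsilon$. Boundary terms at $y=\frac12$ and the layer of the other wall contribute $O(e^{-c/\varepsilon})N^2$, and we omit them. Put
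$$\Theta=\beta\theta,\qquad G=\beta\,\mathsf J\partial_yL,\qquad a(g_1,g_2)=\varepsilon\int\mathsf D\partial_yg_1\cdot\partial_yg_2 .$$
By (5.5), the singular term in (5.4) equals $\int G\cdot W$, up to an error $O(\eta N^2)$ after integration in time.

By (4.1), $\beta\mathsf JL=-\varepsilon\mathsf D\partial_y\Theta-h\mathsf J\Theta$. At the wall, $\mathsf JL\cdot W=-U_\tau^0\cdot\mathcal R\beta$ and $\Theta=0$. Integration by parts gives $\int G\cdot\Theta=a(\Theta,\Theta)$ and
$$\int G\cdot W=\int_{y=0}\beta\,U^0_\tau\cdot\mathcal R\beta+a(\Theta,W)+\int h\mathsf J\Theta\cdot\partial_yW . \tag{5.8}$$

The horizontal part of (5.1) reads
$$\partial_tW_\tau-h\mathsf J\partial_yW_\tau-\varepsilon\mathsf D\partial_y^2W_\tau-G=r .$$
Since $|U_3^a|+|B_3^a-h|\lesssim y+\varepsilon$,
$$|r|\lesssim|\nabla_xW|+\varepsilon|\Delta_xW|+(y+\varepsilon)|\partial_yW|+\frac{|w_3|+|b_3-\beta|}\varepsilon+|W|+|\nabla_xp|+|F| .$$
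Step 1 gives $[\varepsilon r]\lesssim\sqrt\eta\,N$. Test the equation with $\Theta$ and substitute in (5.8):
$$\int G\cdot W=\int_{y=0}\beta\,U^0_\tau\cdot\mathcal R\beta+2a(W,\Theta)-a(\Theta,\Theta)+\int(\partial_tW_\tau-r)\cdot\Theta .$$

The wall term is $O(\|W\|^2)$ by (2.2). The two $a$-terms combine with the dissipation to give $a(W-\Theta,W-\Theta)$. In the last term, integrate by parts in time. By (5.7), its time integral is $O(\sqrt\eta)(N^2+\sup_I\|W\|^2)$.

Do the same at the other wall, integrate (5.4) up to each $t\in I$, and absorb $\sup_I\|W\|^2$. For small $\eta$ we get
$$N_*^2:=\varepsilon\|\partial_y(W-\Theta)\|_I^2+\varepsilon\|\nabla_xW\|_I^2\lesssim\Lambda^2+\sqrt\eta\,N^2, \tag{5.9}$$
where derivatives are taken in each half separately. Since $b_\tau=\mathcal Rb_n$ on $\Gamma$, we also have
$$N\lesssim N_*+\|\beta\|_{I,\Gamma}+\Lambda. \tag{5.10}$$
It remains to estimate $\beta$.

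*Step 3: the wave travelling toward the wall.* Let $s$ be the sign at $y=0$. On all of $\Omega$ put
$$z=w+sb,\qquad Z=U^a-sB^a,\qquad v=\mu w+s\mu^{-1}b .$$
Then $Z_3=-|h|+O(y+\varepsilon)$.

Write $z=\zeta+\nabla\psi$ with $\zeta=\mathbb Pz$. The function $\psi$ is harmonic, with $\partial_y\psi=sb_3$ on $\Gamma$. Its Fourier series gives
$$\sup_y\|\nabla\psi\|_{I,y}\lesssim N,\qquad\sqrt\varepsilon\,\|\nabla^2\psi\|_I\lesssim\sqrt\eta\,N. \tag{5.11}$$
It also shows that $\nabla_x\psi|_{y=0}$ equals $-s\mathcal R\beta$ plus a smoothing operator applied to $b_n$. Since $z_\tau=s\mathcal R\beta$ at $y=0$,
$$\|\zeta_\tau-2s\mathcal R\beta\|_{I,0}\lesssim\Lambda. \tag{5.12}$$
So the trace of $\zeta$ controls $\beta$.

With $q=p+\partial_t\psi+Z\cdot\nabla\psi$, normalized to have mean zero,
$$\partial_t\zeta+Z\cdot\nabla\zeta+\nabla q=\varepsilon\Delta v+g, \tag{5.13}$$
where
$$|g|\lesssim(1+\varepsilon^{-1}e^{-3c_0d/\varepsilon})(|W|+|\nabla\psi|)+|F| .$$
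We claim that
$$\sqrt\varepsilon\,\|\nabla q\|_I+\|q\|_I\lesssim N. \tag{5.14}$$
For the gradient, apply $1-\mathbb P$ to (5.13) and use (5.3) and (5.11). For $q$ itself, solve $\Delta\varphi=q$ with $\partial_y\varphi|_\Gamma=0$, and test (5.13) with $\nabla\varphi$. One integration by parts gives
$$\|q\|_I\lesssim\|\zeta\|_I+\|\zeta\|_{I,\Gamma}+\varepsilon\|\nabla v\|_I+\varepsilon\|\partial_yv\|_{I,\Gamma}+[W]+[\nabla\psi]+\Lambda .$$
Each term is $O(N)$. For the trace of $\partial_yv$, use the trace inequality and (5.3).

*Step 4: the trace estimate.* Let $\ell=M\varepsilon$. Let $\phi(y)$ be the continuous piecewise linear function that is $0$ on $[0,\ell]$ and $[\frac12,1]$, and $1$ on $[2\ell,\frac14]$. Put
$$\mathcal T^2=\ell^{-1}\int_\ell^{2\ell}\|\zeta\|_{I,y}^2\,dy.$$
Test (5.13) with $\phi\zeta$. The transport term gives $-\frac12\int\phi'Z_3|\zeta|^2$, and the term at the final time is nonnegative. Therefore
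$$\mathcal T^2\lesssim\Lambda^2+\Big|\iint\phi'q\,\zeta_3\Big|+\varepsilon\Big|\iint\nabla v:\nabla(\phi\zeta)\Big|+\iint\phi|g||\zeta| .$$
We bound the three integrals.

- *Source.* The last one is $O(\Lambda^2+e^{-c_0M}N^2)$.
- *Pressure.* The region $\frac14<y<\frac12$ contributes $O(N\Lambda)$ by (5.14). On $[\ell,2\ell]$, replace $q$ by its projection onto $\varepsilon|k|\le\eta$. Write $\zeta_3=-\int_0^y\operatorname{div}_x\zeta_\tau$ and integrate by parts in $x$. We have $\|\zeta\|_{I,y}\lesssim\sqrt M\,N$ for $y\le2\ell$. With (5.6) and (5.14), the contribution is $O(M^{3/2}\sqrt\eta\,N^2)$.
- *Viscosity.* By the decay of $\Theta$ and (5.11), the norms of $\sqrt\varepsilon\,\nabla v$ and $\sqrt\varepsilon\,\nabla\zeta$ on the support of $\phi$ are $O(N_1)$, where $N_1=N_*+(e^{-c_0M}+\sqrt\eta)N$. So this integral is $O(N_1^2+N_1\mathcal T)$.

For $\ell\le y\le2\ell$, integrate $\partial_y(W-\Theta)$ and $\partial_y\nabla_x\psi$ from the wall. This shows that $\zeta_\tau(y)-\zeta_\tau(0)$ is $O(\sqrt M\,N_1)$ in $L^2(I\times\mathbb T^2)$. Together with (5.12), and the same argument at the other wall,
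$$\|\beta\|_{I,\Gamma}^2\lesssim MN_*^2+N\Lambda+(e^{-c_0M}+M^{3/2}\sqrt\eta)N^2 .$$
Insert this and (5.9) in (5.10), and use $\Lambda\le N$:
$$N^2\lesssim MN\Lambda+(e^{-c_0M}+M^{3/2}\sqrt\eta)N^2 .$$
Choose $M$ large, and then $\eta$ small. ∎

### 5.3 Middle frequencies

For $m\in C_c^\infty(\mathbb R^2)$ we use the elementary bound
$$\|m(\varepsilon D)(ag)-a\,m(\varepsilon D)g\|_{L^2_x}\le C_m\,\varepsilon\|\nabla_xa\|_\infty\|g\|_{L^2_x}. \tag{5.15}$$

**Lemma 10.** Suppose all profiles are stable, and fix a compact annulus $\mathcal C\subset\mathbb R^2\setminus0$. For small $\varepsilon$, $N\lesssim\Lambda$ whenever $W$ and $p$ have frequencies in $\varepsilon k\in\mathcal C$.

*Proof. Step 1: frozen coefficients.* Let $\mathcal C'$ be a slightly larger annulus. Consider the half-line resolvent problem at a profile, with source $F$, $\xi\in\mathcal C'$ and $\operatorname{Re}\lambda\ge0$. Let $\mathcal A_\xi$ be the half-line version of $\mathcal A$.

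The energy identity bounds $\|W\|_{H^1}$ by $C(\|F\|+\|e^{-c_0Y}W\|)$. Self-adjointness and elliptic regularity of $\mathcal A_\xi$ then give
$$(1+|\lambda|)\|W\|+\|W\|_{H^2}+\|p\|_{H^1}\lesssim\|F\|+\|e^{-c_0Y}W\| .$$

The last term can be dropped, uniformly over the compact set of profiles. Otherwise there is a sequence with $\|e^{-c_0Y}W\|=1$ and $F\to0$. Along it, $\lambda$ is bounded and $W$ is bounded in $H^2$. A subsequence converges to a mode with $\operatorname{Re}\lambda\ge0$, which contradicts stability.

The resolvent exists for large real $\lambda$. By this bound it extends to $\operatorname{Re}\lambda\ge0$ and is uniformly bounded there. The Laplace transform and Plancherel's theorem now bound the solution in $L^2$ of time by the source. Initial data are handled by subtracting $e^{-t\mathcal A_\xi}W(0)$, which lies in $L^2H^1$. After rescaling, solutions of a frozen half-space problem with frequencies in $\mathcal C'/\varepsilon$ satisfy
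$$\varepsilon^{-1/2}\|W\|_I\lesssim\|W(t_0)\|+\sqrt\varepsilon\,\|F\|_I. \tag{5.16}$$

*Step 2: localization.* Define
$$\|(W,p)\|_{\mathcal Y}=\varepsilon^{-1/2}\|(W,\varepsilon\nabla W,\varepsilon^2\nabla^2W,\varepsilon\partial_tW,p,\varepsilon\nabla p)\|_I .$$
The lower bound on the frequencies, the trace inequality, (5.3) and (5.4) give
$$\|(W,p)\|_{\mathcal Y}\lesssim N\lesssim[W]+\Lambda. \tag{5.17}$$

Choose finitely many smooth $\chi_j(t,x,y)$, supported in balls of radius $\rho$ centred on $[0,T]\times\Gamma$. Require $\sum\chi_j^2\le1$, with equality near $[0,T]\times\Gamma$. Let $m$ be smooth, supported in $\mathcal C'$ and equal to 1 on $\mathcal C$. Start from $m(\varepsilon D)\chi_j(W,p)$ and restore the constraints in two steps.

1. The divergence is $g=m(\varepsilon D)(\nabla\chi_j\cdot W)$. Subtract $\nabla_x\Delta_x^{-1}g$ from the horizontal components. This preserves the no-slip condition.
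2. Let $e$ be the resulting value of $\mathcal Mb$ on the wall. From the magnetic field subtract $(e\,\vartheta'(y/\varepsilon),-\varepsilon\operatorname{div}_xe\;\vartheta(y/\varepsilon))$, where $\vartheta\in C_c^\infty$, $\vartheta(0)=0$ and $\vartheta'(0)=1$.

Apply (5.15) to $m$ and to $m\xi/|\xi|$. It gives $\|e\|_{L^2_x}\le C_\rho\varepsilon\|b_n\|_{L^2_x}\le C_\rho\sqrt\varepsilon\,\|b\|$. The same bound holds for $\partial_te$, with $\|b\|+\|\partial_tb\|$ on the right.

Thus the corrected pair $(W_j,p_j)$ satisfies all the constraints. It differs from $\chi_j(W,p)$ by at most $C_\rho\varepsilon N$ in $\mathcal Y$, and $W_j(t_0)$ differs from $\chi_jW(t_0)$ by at most $C_\rho\varepsilon N$ in $L^2$.

Let $\mathcal L_j$ be the operator frozen at the centre of the $j$-th ball. On that ball, (4.2) gives
$$|(\mathcal L-\mathcal L_j)W|\lesssim(\rho+\varepsilon)(|\nabla W|+\varepsilon^{-1}|W|).$$
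So $W_j$ solves the frozen problem with source $\chi_jF+\chi_j(\mathcal L_j-\mathcal L)W+r_j$, where $\sqrt\varepsilon\,\|r_j\|_I\le C_\rho\varepsilon N$. Square (5.16) and sum over $j$. The layer weight is exponentially small where $\sum\chi_j^2\neq1$, so
$$[W]^2\lesssim\Lambda^2+(\rho^2+C_\rho\varepsilon^2)N^2 .$$
Choose $\rho$ small, then $\varepsilon$ small, and use (5.17). ∎

### 5.4 Proof of Proposition 8

Suppose first that the frequencies satisfy $\varepsilon|k|\ge K$. Then $\|\nabla W\|\le\varepsilon K^{-1}\|\nabla^2W\|$ and $\|b\|_{I,\Gamma}^2\lesssim\Lambda^2+K^{-1}\varepsilon\|\nabla W\|_I^2$. By (5.3), $N\lesssim\Lambda$ for a fixed large $K$.

Now let $F=0$ and $W(t_0)\in\mathcal V$. Take a smooth partition $1=m_1+m_2+m_3$, with supports in $|\xi|\le\eta$, $\eta/2\le|\xi|\le2K$ and $|\xi|\ge K$. Each $m_i(\varepsilon D)W$ solves (5.1) with an admissible commutator source. By (5.15) and (4.2), this source has norm $O(\sqrt\varepsilon\,N)$. The three estimates give $N\lesssim\Lambda+\sqrt\varepsilon\,N$, so $N\lesssim\Lambda$.

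By (5.4), $\sup_I\|W\|\lesssim N$. Gronwall's lemma removes $\|W\|_I$ from $\Lambda$:
$$\sup_I\|W\|+N\lesssim\|W(t_0)\|+\varepsilon\|\nabla W(t_0)\| .$$

For data in $\mathcal H$, use (5.4) directly on $[t_0,t_0+\varepsilon]$, where the growth rate is $O(1/\varepsilon)$. With the trace inequality, this proves the proposition on that interval. It also gives a time in it at which $\varepsilon\|\nabla W\|\lesssim\|W(t_0)\|$, and we restart there. Duhamel's formula handles $F$. ∎

**A variant.** Suppose only that no profile has a mode with $\operatorname{Re}\lambda\ge\gamma$, where $\gamma>0$. Then
$$\|\mathcal U^\varepsilon(t,t_0)\|\le C_\gamma e^{\gamma(t-t_0)/\varepsilon}. \tag{5.18}$$
To see this, insert the weight $e^{-2\gamma(t-t_0)/\varepsilon}$ in all time integrals. The low- and high-frequency estimates, (5.3) and (5.17) hold on $[t_0,t]$ for every $t$. Their squares therefore persist under any nonincreasing weight. The weighted form of (5.16) follows from the resolvent bound on $\operatorname{Re}\lambda\ge\gamma$. The rest of the proof is unchanged.

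## 6. Proofs of Theorem 2 and Corollary 4

*Proof of Theorem 2.* The difference $W=V^\varepsilon-V^a$ must solve (5.1) on $I=[0,T]$ with $F=-R-Q(W,W)$. Put
$$\|W\|_X=\sup_I(\|W\|+\varepsilon\|\nabla W\|)+\sqrt\varepsilon\,\|\nabla W\|_I+\varepsilon^{3/2}\|\nabla^2W\|_I .$$
Proposition 8, (5.2) and (2.3) give, for the linear problem,
$$\|W\|_X\lesssim\delta+\|F\|_{L^1L^2}+\sqrt\varepsilon\,\|F\|_I .$$
Agmon's inequality $\|W\|_\infty^2\lesssim\|W\|_{H^1}\|W\|_{H^2}$ gives $\|W\|_{L^2L^\infty}\lesssim\varepsilon^{-1}\|W\|_X$. Hence
$$\|Q(W_1,W_2)\|_{L^1L^2}+\sqrt\varepsilon\,\|Q(W_1,W_2)\|_I\lesssim\varepsilon^{-3/2}\|W_1\|_X\|W_2\|_X .$$
For small $c$, the contraction principle gives a solution with $\|W\|_X\lesssim\delta+\varepsilon^J$. As usual, strong solutions are unique, and they stay bounded in $H^2$ for data in $\mathcal V\cap H^2$.

For the uniform bound, Agmon's inequality gives $\|e^{-t\mathcal A}\|_{L^2\to L^\infty}\lesssim t^{-3/4}$ and $\|e^{-t\mathcal A}W(0)\|_\infty\lesssim\varepsilon^{-3/2}\delta$. At each time,
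$$\|\mathcal LW+Q(W,W)+R\|\lesssim\varepsilon^{-1}\|W\|_X(1+\|W\|_\infty)+\varepsilon^J .$$
Duhamel's formula for $e^{-\varepsilon t\mathcal A}$ on $[\max(0,t-\varepsilon),t]$ yields
$$\sup_I\|W\|_\infty\lesssim\varepsilon^{-3/2}(\delta+\varepsilon^J)\big(1+\sup_I\|W\|_\infty\big).$$
This proves (1.5), and (1.6) follows from (4.2).

Finally, $\nabla V^a$ equals $\partial_yL^\varepsilon$ in the normal direction plus a bounded term, and $\partial_yL^\varepsilon$ is bounded in $L^1$. Also $\sqrt\varepsilon\,\|\nabla W\|_I=O(\varepsilon^{3/2})$ and
$$\int_0^\infty\mathsf D\partial_YL\cdot\partial_YL\,dY=\mu|h||U^0|^2 .$$
These give (1.7). ∎

*Proof of Corollary 4.* Theorem 1 gives $V^0$. Since $U^0|_\Gamma=0$ at $t=0$, Theorem 3(a) shows that all profiles are stable for a short time. By Proposition 7 we may take $V^a(0)=V_0$, and Theorem 2 applies with $\delta=0$.

For the second part, suppose that $U^0=0$ on $[0,t_*]\times\Gamma$ for some $t_*>0$. Then (3.3) and (1.3) give $B^0=\bar B$ there.

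Let $A(t)=\int_0^t\alpha$. By (1.4), $\|V^0-\bar V\|\lesssim A$. Interpolation with $H^{12}$ gives $\|V^0-\bar V\|_{C^1}\lesssim A^{3/4}$. Let $\bar z(t,y)$ and $\bar f_0(y)$ be the horizontal means of $U^0_\tau+\operatorname{sgn}(\bar B_3)(B^0-\bar B)_\tau$ and of $f_{0,\tau}$. Then
$$\partial_t\bar z-|\bar B_3|\partial_y\bar z=\alpha\bar f_0+O(A^{3/2}).$$
Integrating along the characteristic that ends at $(t,0)$ gives
$$0=\bar z(t,0)=A(t)\big(\bar f_0(0)+O(t)\big).$$
This is false for small $t$. Hence the wall integral in (1.7) is positive for every $t>0$.

If two values of $\mu$ gave the same limit, subtracting the two laws (1.3) would give $U^0|_\Gamma=0$, which we have just excluded. ∎

## 7. Proof of Theorem 3

For (a) and (b), scaling and the symmetry $B\mapsto-B$ reduce us to $h=1$. Primes denote $\partial_Y$.

### (a) Small slip

Let $\delta=|U^0|\le1$, and let $W$ be a mode with $\operatorname{Re}\lambda\ge0$. Put
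$$D^2=\|W'\|^2+|\xi|^2\|W\|^2,\qquad N^2=D^2+|b(0)|^2 .$$
Then $|W(Y)|\le(1+\sqrt Y)N$, and the energy identity gives $D^2\lesssim\delta N^2$. Constants here depend only on $\mu$. If $|\xi|\ge1$, then $|b(0)|^2\le D^2$, so $N^2\lesssim\delta N^2$.

Let $|\xi|\le1$. With $z=w+b$, $v=\mu w+\mu^{-1}b$ and $\tilde\lambda=\lambda+i\xi\cdot(U^0-B^0)_\tau$,
$$\tilde\lambda z-z'+\nabla p=\Delta v+g,\qquad|g|\lesssim\delta Ne^{-Y/2}.$$
Put $l(a)=a_3-i\xi\cdot a_\tau/|\xi|$ and $q=l(\nabla p)=p'+|\xi|p$. The divergence of the equation is
$$(\partial_Y-|\xi|)(q-g_3)=|\xi|g_3+i\xi\cdot g_\tau .$$
Integration from infinity gives $|q|\lesssim\delta Ne^{-Y/2}$. So $m=l(z)$ satisfies
$$\tilde\lambda m-m'=\Delta l(v)+O(\delta Ne^{-Y/2}),\qquad m(0)=2b_3(0).$$
Multiply by $\min(Y,1)\bar m$ and take real parts:
$$\int_0^1|m|^2\lesssim D^2+DN+\delta N^2 .$$
Hence $|b(0)|^2\lesssim\int_0^1|m|^2+D^2\lesssim\sqrt\delta\,N^2$.

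In both cases $N=0$ if $\delta$ is small. ∎

### (b) Large slip

Write $e=e^{-Y}$ and $S=1-e$. After a rotation, the profile is $U=(AS,0,0)$, $B=(\mu AS,0,1)$. Take $\xi=(k,0)$ with $k>0$, and
$$w=(\varphi',0,-ik\varphi),\qquad b=(a',0,-ika),\qquad q=ikp .$$
With $\rho=ikA$ and $\Delta=\partial_Y^2-k^2$, the mode equations are
$$\begin{aligned}
\mu\Delta\varphi'+a''&=(\lambda+\rho S)\varphi'-\rho e\varphi-\rho\mu(Sa'-ea)+q,\\
\mu^{-1}\Delta a+\varphi'&=(\lambda+\rho S)a-\rho\mu S\varphi,\\
q'&=k^2\big(\mu\Delta\varphi-(\lambda+\rho S)\varphi+\rho\mu Sa+a'\big),
\end{aligned} \tag{7.1}$$
with $\varphi(0)=\varphi'(0)=0$ and $a'(0)=ka(0)$.

Set
$$k=\rho^4,\qquad\lambda=-\rho+\rho^2\omega .$$
We regard $\rho$ as a small complex parameter, and $\omega$ as a complex parameter near a negative number $\omega_*$ to be chosen. The physical values are $\rho=iA^{-1/3}$.

*Solutions at infinity.* The limiting system, with $e=0$, has three solutions proportional to $e^{-\alpha_iY}$ that are analytic in $(\rho,\omega)$. The first has
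$$\alpha_1=k,\qquad(\varphi,a)=(\rho\omega/\mu,\;1-\rho^3/\mu),\qquad q=O(k).$$
The other two have $q=0$ and
$$\big(\rho^2\omega-\mu(\alpha^2-k^2)\big)\big(\rho^2\omega-\mu^{-1}(\alpha^2-k^2)\big)=(\rho\mu-\alpha)^2 .$$
Apply the implicit function theorem, once after substituting $\alpha=\rho\mu-\rho^2g$ and dividing by $\rho^4$, and once at $\alpha=1$. This gives
$$\alpha_2=\rho\mu-\rho^2\sqrt{(\mu^3-\omega)(\mu-\omega)}+O(\rho^3),\qquad(\varphi,a)=(1,-r)+O(\rho),$$
$$\alpha_3=1+O(\rho),\qquad(\varphi,a)=(1,\mu)+O(\rho),$$
where $r=r(\omega)=\sqrt{(\mu^3-\omega)/(\mu-\omega)}$. For physical $\rho$, all three exponents have positive real part.

We use the conjugation lemma [13]. It concerns a first-order system whose coefficients are analytic in parameters and converge at rate $e^{-Y}$. Locally in the parameters, such a system is conjugated to its limit by an invertible matrix $\mathrm{Id}+O(e^{-Y/2})$ that is analytic in the parameters. We obtain three analytic families of solutions of (7.1) with the asymptotics above.

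At $\rho=0$ they span $(0,1)$, $(1,-r)$ and $(1,\mu)e$. So a unique combination of them, analytic in $(\rho,\omega)$, has $\varphi(0)=\varphi'(0)=0$ and $a(0)=1$. Write it as $\sum\rho^j(\varphi_j,a_j)$.

Then $(\varphi_0,a_0)=(0,1)$, and the coefficient of the second solution is $O(\rho)$. Since $\alpha_2=O(\rho)$, as $Y\to\infty$ we have $(\varphi_1',a_1')\to0$, while $(\varphi_2',a_2')$ tends to a multiple of $(1,-r)$. The coefficients of $q$ through order $\rho^2$ are constant in $Y$ and vanish at infinity, so they are zero.

*First order.* The equations are $\mu\varphi_1'''+a_1''=\mu e$ and $\varphi_1'+a_1''/\mu=-e$. Their unique solution under the conditions above is
$$\varphi_1=(1+Y)e-1,\qquad a_1=\mu\varphi_1 .$$
In particular $a_1'(0)=0$.

*Second order.* For $u=\varphi_2'$ and $c=a_2'$,
$$\mu u''+c'=(1-\mu^2)eS+\mu^2Ye,\qquad u+c'/\mu=\omega+\mu-\mu(1+Y)e .$$
Thus $u(\infty)=\omega+\mu$ and $c(\infty)=-r(\omega+\mu)$. Multiply the first equation by $S$ and the second by $\mu e$, add, and integrate. The terms in $u$ cancel, because $S''=-e$ and $u(0)=S(0)=0$. We get
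$$c(\infty)-c(0)=\tfrac13(1-\mu^2)+\mu(\omega+\mu).$$

The remaining boundary condition is therefore
$$0=\rho^{-2}(a'(0)-k)=\mathcal F(\omega)+O(\rho),\qquad\mathcal F(\omega)=\tfrac13(\mu^2-1)-(\mu+r(\omega))(\mu+\omega).$$
We have $\mathcal F(0)=-\frac13(5\mu^2+1)<0$, and $\mathcal F(\omega)\to+\infty$ as $\omega\to-\infty$. Choose $\omega_*<0$ with $\mathcal F(\omega_*)=0$.

By Rouché's theorem, for each small $\rho$ there is a root $\omega(\rho)$, and $\omega(\rho)\to\omega_*$. For all large $A$ this gives a mode with
$$\operatorname{Re}\lambda=A^{-2/3}(|\omega_*|+o(1))>0.\qquad∎$$

### (c) Growth of the propagator

We compare a localized mode with a nearly sharp upper bound, as in [6].

Let $\gamma_*>0$ be the supremum of $\operatorname{Re}\lambda$ over all modes of all profiles. It is finite by the energy identity. Choose $\gamma>\gamma_*$ and a mode $(\lambda,\xi,\hat W)$ at a point $(t_*,x_*)$ such that
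$$(K+1)(\gamma-\operatorname{Re}\lambda)<\tfrac14\operatorname{Re}\lambda .$$
Let $[t_0,t_1]\subset[0,T]$ contain $t_*$ and have length $(K+1)\varepsilon|\log\varepsilon|/\operatorname{Re}\lambda$.

Multiply $e^{i\xi\cdot x/\varepsilon}\hat W(y/\varepsilon)$ and its pressure by a cutoff $\chi$ of radius $\sqrt\varepsilon$ centred at $(x_*,0)$. A smooth multiplier $m(\varepsilon D)$ acts on $\chi e^{i\xi\cdot x/\varepsilon}$ as $m(\xi)$, with relative error $O(\sqrt\varepsilon)$. So the two corrections of Lemma 10 have relative size $O(\sqrt\varepsilon)$, and they produce a field $W_0\in\mathcal V$.

On the support of $W_0$, for $t\in[t_0,t_1]$, the coefficients differ from the frozen ones by a relative amount $O(\sqrt\varepsilon)$. Hence $e^{\lambda(t-t_0)/\varepsilon}W_0$ solves (5.1) with
$$\|F(t)\|\lesssim\varepsilon^{-1/2}e^{\operatorname{Re}\lambda\,(t-t_0)/\varepsilon}\|W_0\| .$$
Duhamel's formula and (5.18) give
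$$\frac{\|\mathcal U^\varepsilon(t_1,t_0)W_0\|}{\|W_0\|}\ge\varepsilon^{-K-1}-C\sqrt\varepsilon\,e^{\gamma(t_1-t_0)/\varepsilon}\ge\varepsilon^{-K-1}(1-C\varepsilon^{1/4}).$$
This exceeds $\varepsilon^{-K}$ for small $\varepsilon$. ∎

## References

Standard facts on the Stokes operator and strong solutions can be found in [2].

1. S. Benzoni-Gavage and D. Serre, *Multi-dimensional Hyperbolic Partial Differential Equations*, Oxford University Press, 2007.
2. P. Constantin and C. Foias, *Navier–Stokes Equations*, University of Chicago Press, 1988.
3. X. Cui, S. Li and F. Xie, Vanishing viscosity limit for compressible magnetohydrodynamics equations with transverse background magnetic field, arXiv:2209.10779.
4. X. Cui, S. Li and F. Xie, Uniform regularity estimates and inviscid limit for the compressible non-resistive magnetohydrodynamics system, arXiv:2108.12969.
5. B. Desjardins, E. Dormy and E. Grenier, Stability of mixed Ekman–Hartmann boundary layers, *Nonlinearity* 12 (1999), 181–199.
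6. B. Desjardins and E. Grenier, Linear instability implies nonlinear instability for various types of viscous boundary layers, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20 (2003), 87–106.
7. D. Gérard-Varet and M. Prestipino, Formal derivation and stability analysis of boundary layer models in MHD, arXiv:1612.02641.
8. O. Guès, G. Métivier, M. Williams and K. Zumbrun, Existence and stability of noncharacteristic boundary layers for the compressible Navier–Stokes and viscous MHD equations, *Arch. Ration. Mech. Anal.* 197 (2010).
9. J. Hartmann, Theory of the laminar flow of an electrically conductive liquid in a homogeneous magnetic field, *K. Dan. Vidensk. Selsk. Mat.-Fys. Medd.* 15 (1937).
10. S. Li, T. Tang and Y. Tang, A Kato-type criterion for vanishing viscosity and magnetic diffusivity limits for compressible magnetohydrodynamics, arXiv:2611.14096.
11. C.-J. Liu, F. Xie and T. Yang, Justification of Prandtl ansatz for MHD boundary layer, *SIAM J. Math. Anal.* 51 (2019).
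12. C.-J. Liu, T. Yang and Z. Zhang, Analysis on Tollmien–Schlichting wave in the Prandtl–Hartmann regime, arXiv:2110.04979. (Instability in a different scaling regime from Theorem 3(b).)
13. G. Métivier and K. Zumbrun, Large viscous boundary layers for noncharacteristic nonlinear hyperbolic problems, *Mem. Amer. Math. Soc.* 175 (2005).
14. Š. Nečasová, T. Tang, Y. Tang and L. Zhu, On the vanishing viscosity and magnetic diffusion limit for incompressible magnetohydrodynamics, arXiv:2607.13813.
15. F. Rousset, Stability of large amplitude Ekman–Hartmann boundary layers in MHD: the case of ill-prepared data, *Comm. Math. Phys.* 259 (2005).
16. K. Stewartson, On the motion of a non-conducting body through a perfectly conducting fluid, *J. Fluid Mech.* 8 (1960).
17. S. Wang and Z. Xin, Boundary layer problems in the viscosity-diffusion vanishing limits for the incompressible MHD systems, arXiv:1706.07898.
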